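\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\noindent{\bf Proof.\,\ }}{\hfill\mbox{$\Box$}\smallskip}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\title{Rough isometries of percolation clusters on nonamenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ab\'ert asked whether infinite clusters of two independent Bernoulli percolations on a Cayley graph are almost surely roughly isometric (quasi-isometric). We prove that they are, on every Cayley graph of every nonamenable group, for all parameters strictly between $p_c$ and the $\ell^2$ threshold $p_{2\to2}$. The two parameters need not be equal, so the whole phase has a single rough isometry type. Beyond nonamenability, no assumption is made on the geometry of the group.
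\end{abstract}

\section{Introduction}

In 2003 Ab\'ert asked whether two infinite clusters of independent bond percolations on a Cayley graph, each with its own graph metric, must look the same at large scales (see~\cite{Peled} for the history). The precise notion is the following.

\begin{definition}
Metric spaces $X$ and $Y$ are roughly isometric with parameters $(M,D,C)$ if some map $T:X\to Y$ satisfies
\[
M^{-1}d_X(x_1,x_2)-D\le d_Y(Tx_1,Tx_2)\le Md_X(x_1,x_2)+D
\]
for all $x_1,x_2$, and every point of $Y$ is within distance $C$ of $T(X)$.
\end{definition}

Because the question seemed hard, Szegedy proposed a simpler one in which connectivity is ignored and the graph is $\mathbb Z$. After progress by Peled~\cite{Peled}, that problem was solved by Basu and Sly~\cite{BS}. Here we return to the original question.

Let $G$ be a Cayley graph of a finitely generated nonamenable group. Following Hutchcroft~\cite{HutHyp}, let $p_{2\to2}$ be the supremum of those $p$ for which the matrix $\P_p(x\leftrightarrow y)$ is a bounded operator on $\ell^2$.

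\begin{maintheorem}\label{t:main}
Let $p,p'\in(p_c,p_{2\to2})$, and take independent bond percolations on $G$ with these parameters. There is a constant $L=L(G,p,p')$ such that almost surely every infinite cluster of the first is $(L,1,L)$-roughly isometric to every infinite cluster of the second.
\end{maintheorem}

The interval in Theorem~\ref{t:main} is known to be nonempty for all Cayley graphs of nonamenable hyperbolic groups~\cite{HutHyp}, for products with a regular tree of degree at least three~\cite{HutNon}, and for a suitable generating set of any nonamenable group (\cite{PSN}, see~\cite{HutL2}). A recent preprint~\cite{OAI} proves that it is nonempty for every nonamenable Cayley graph. Our proof uses none of these results.

In this phase there are infinitely many infinite clusters. They cannot be told apart on large scales, from each other or from the clusters at other parameters.

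\begin{maintheorem}\label{t:type}
There is a graph $Y_G$ such that, for each $p\in(p_c,p_{2\to2})$, almost surely all infinite clusters are roughly isometric to $Y_G$.
\end{maintheorem}

We make no claim about amenable groups or about $p\ge p_{2\to2}$.

{\bf Related Results} Basu, Sidoravicius and Sly~\cite{BSS} extended the method of~\cite{BS} to embeddings of random fields. Li, Yu and Zheng~\cite{LYZ} showed that independent random subsets of a product of two trees, with the \emph{ambient} metric, are not roughly isometric. Theorem~\ref{t:main} applies to the same graphs and gives the opposite answer for clusters. The paper~\cite{LYZ} also reports an announcement by Athreya and Troscheit of rough isometries between independent Galton--Watson trees, under conditions on the offspring law. Clusters on a regular tree are Galton--Watson trees, and we claim no priority in that case. We know of no earlier positive answer to the cluster question on a one-ended group.

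\subsection{Proof Outline}

From~\cite{BS} we take the plan of bounding recursively the probability that a given object can be matched with a random one, and of improving this probability by trying many positions for the difficult parts. Two new difficulties arise. A cluster contains arbitrarily large and complicated finite subgraphs of $G$, which we know no way to match except by copying them. Also, its branches are not independent, because they compete for room in $G$.

We decompose a cluster $K$ into a tree of finite \emph{blocks}. Call a branch \emph{good} if most independent clusters match it, and call what remains after the good branches are removed the \emph{core}. We build a partner for $K$ by copying the core exactly and replacing the good branches by fresh clusters. The copy costs a constant factor in probability for each vertex. To recover this cost we cut the core at small branching blocks. At each cut we insert a fresh cluster and attach the rest of the copy to it at any of about $N$ places. This gains a factor $N$ and distorts distances by a bounded amount. We show that such cuts have positive density in every large rooted part of the core, so for large $N$ the gains outweigh the costs.

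Each insertion translates everything beyond it, so distant parts of the copy may collide. The blocks are designed with this in mind. They absorb the portions of $K$ that would be likely to cause a collision, and $\ell^2$ boundedness keeps them small. The remaining collisions are avoided by the Lov\'asz local lemma.

The result is that nearly every $K$ has a set of partners of probability at least a fixed constant. To raise this constant to nearly one, we split each of the two clusters into many independent clusters and apply Hall's theorem.

\subsubsection{Parameters}
The parameters are chosen in the order
\[
R;\quad n_0,C_1,\Lambda;\quad \Lambda_0,t_0,\eta;\quad r,\varepsilon;\quad t;\quad \delta,m;\quad \delta',\rho,\rho';\quad L_0,L.
\]
None depends on the level $n$ of the induction. The constants in Sections~\ref{s:blocks} and~\ref{s:good} do not depend on $\eta,r,\varepsilon$, provided that~\eqref{e:Qsmall} holds. The letter $C$ denotes constants that may depend on $G,p,p'$ and on the parameters already fixed.

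\subsection{Organization of the paper}
Section~\ref{s:prelim} collects basic tools. Section~\ref{s:rec} states the recursive theorem and deduces Theorems~\ref{t:main} and~\ref{t:type}. Blocks are constructed in Section~\ref{s:blocks}, and the density of cuts is estimated in Section~\ref{s:good}. Section~\ref{s:links} describes the insertions, which are used in Section~\ref{s:embed} to prove the main estimate. Section~\ref{s:finish} completes the induction.

\section{Preliminaries}\label{s:prelim}

Let $\Gamma$ be the group, $o$ its identity, $\Delta$ the degree of $G$ and $|x|$ the word length. The group acts on $G$ on the left. The cluster $K(x)$ is regarded as a subgraph of $G$. Distances are intrinsic unless we say ``$G$-distance''. The \emph{depth} $\dep(x)$ of a vertex in a rooted graph is its distance from the root, and $|X|$ is the number of vertices of $X$.

Fix $p,p'\in(p_c,p_{2\to2})$. Let $\mu,\mu'$ be the corresponding laws of $K(o)$, and $\mu_\infty,\mu'_\infty$ these laws conditioned on $|K(o)|=\infty$. Statements in this section hold for both parameters. Besides the Harris and BK inequalities~\cite{Grimmett}, we use three results.

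\begin{itemize}
\item (Hermon--Hutchcroft~\cite{HH}.) We have $\mu(k\le|K|<\infty)\le e^{-ck}$ for some $c>0$. Infinite clusters almost surely have anchored expansion, and hence exponential growth.
\item (Lyons--Schramm~\cite{LS}, with ergodicity.) A measurable property of clusters that is invariant under a change of root has $\mu_\infty$-probability $0$ or $1$.
\item (Local lemma~\cite[Chapter 5]{AS}.) Consider finitely many events $E$, each determined by $v(E)$ out of a family of independent variables. Suppose that for each variable $\xi$,
\begin{equation}\label{e:LLL}
\sum_{E\text{ depending on }\xi}2^{v(E)}\P(E)\le\tfrac14 .
\end{equation}
Then with positive probability none of the events occurs. Given that no event in some subfamily occurs, each $E$ has conditional probability at most $2^{v(E)}\P(E)$.
\end{itemize}

\subsection{Kernels}
We identify $f:\Gamma\to[0,\infty)$ with the kernel $f(x,y)=f(x^{-1}y)$ and write $\|f\|$ for its operator norm on $\ell^2(\Gamma)$. Thus $\sum_{x,y\in X}f(x,y)\le\|f\||X|$. At the parameter $\max(p,p')$, let $\tau(x)$ be the probability that $o\leftrightarrow x$, and let $\tau_\ell(x)$ be the probability that an open self-avoiding path of length $\ell$ joins $o$ to $x$. The next lemma is a variant of~\cite[Section 3]{HutL2}.

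\begin{lemma}
For some $\kappa>0$ the kernel $\hat\tau=\sum_{\ell\ge0}e^{2\kappa\ell}\tau_\ell$ has finite norm.
\end{lemma}
\begin{proof}
Choosing $k$ vertices on the path and applying BK gives $\binom{\ell+1}{k}\tau_\ell\le\tau^{*(k+1)}$. Multiply by $a^k$, where $a=1/(2\|\tau\|)$, and sum over $k$. This gives $(1+a)^{\ell+1}\|\tau_\ell\|\le2\|\tau\|$.
\end{proof}

Let $P$ be the step distribution of simple random walk on $G$. By Kesten's theorem $\|P\|<1$, so we can choose $b>1$ and $b_1>0$ with $\|bP+b_1\tau\|<1$. Put
\[
w=\sum_{k\ge0}(bP+b_1\tau)^{*k},\qquad W=w*w.
\]
These kernels are symmetric, have finite norm, and satisfy $W(x)\ge w(x)\ge\Delta^{-|x|}$ and
\begin{equation}\label{e:w}
\1_o\le w,\qquad P*w\le b^{-1}w,\qquad \tau*w\le b_1^{-1}w,\qquad \1_x*w\le\Delta^{|x|}w.
\end{equation}
So a convolution of factors $P,\tau,\1_x$ is at most $w$ times the product of the corresponding constants.

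\subsection{Cutting and gluing}

\begin{lemma}\label{l:product}
Fix distinct vertices $x_1,\dots,x_k$.
\begin{enumerate}
\item[(a)] On tuples of disjoint graphs joined by exactly $j$ edges of $G$, the product of the laws of $K(x_1),\dots,K(x_k)$ equals $(1-p)^j$ times their joint law.
\item[(b)] Let $F$ be a finite subgraph of $G$, and let $A_i$ be independent with the laws of $K(x_i)$. On the event that the $A_i$ are disjoint and $F\cup\bigcup_iA_i$ is connected and contains $o$, the law of this union is at most $C^{|F|}\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $K(x_1)=A_1\not\ni x_2$, the cluster $K(x_2)$ is that of a fresh percolation on $G\setminus A_1$. Extend this percolation independently to $G$. The cluster of $x_2$ then avoids $A_1$ exactly when all the joining edges are closed. Iterating gives (a), with $j=\infty$ allowed. By (a), in (b) we may replace the $A_i$ by clusters of a single percolation. The union is then obtained as the cluster of $o$ by changing only edges that meet $F$.
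\end{proof}

Suppose a walk in $G$ leads from a graph $X$ to a graph $X'$ at $G$-distance at least two from $X$. Its \emph{connector} is the loop erasure of the segment which ends at the first visit to $X'$ and starts at the last visit to $X$ before that time. The interior of the connector is nonempty and avoids both graphs.

\subsection{Growth}
Let $B_t$ and $\partial B_t$ be the intrinsic ball and sphere around $o$ in $K(o)$, and let $N_t=\E|\partial B_t|$.

\begin{lemma}\label{l:growth}
There is an infinite set of \emph{admissible} $t$ along which $N_t\to\infty$, $\E|B_t|\le CN_t$ and $\E|\partial B_t|^2\le CN_t^2$.
\end{lemma}
\begin{proof}
By BK, $a(t)=\E|B_t|$ is submultiplicative, so $a(t)=e^{gt+o(t)}$. Exponential growth gives $g>0$. Let $g'=3g/4$, and call $t$ admissible if $a(t-s)\le e^{-g's}a(t)$ for all $s\le t$. There are infinitely many such $t$ because $a(t)e^{-g't}$ is unbounded. Taking $s=1$ gives $a(t)\le CN_t$. Splitting two geodesics at their last common vertex and using BK, as in~\cite{AN}, gives
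\[
\E|\partial B_t|^2\le\sum_{s\le t}a(s)a(t-s)^2\le a(t)^2\sum_sa(s)e^{-2g's}\le CN_t^2 .
\]
\end{proof}

\section{Recursive estimates}\label{s:rec}

\begin{definition}
Fix constants $L_0,L$. An \emph{$n$-matching} of rooted graphs $X,X'$ is a relation $\sim$ between their vertices with the following properties, each also required with $X$ and $X'$ exchanged.
\begin{enumerate}
\item[(M1)] Every vertex of $X$ of depth less than $n$ has a partner.
\item[(M2)] If $x\sim x'$ then $\dep(x')\le L_0(\dep(x)+1)$.
\item[(M3)] If $x\sim x'$, $y\sim y'$ and $d(x,y)\le1$, then $d(x',y')\le L$.
\end{enumerate}
\end{definition}

Let $\mathrm{I}_n$ be the statement that independent $K\sim\mu_\infty$ and $K'\sim\mu'_\infty$ are $n$-matched with probability at least $1-\delta$.

\begin{theorem}[Recursive Theorem]\label{t:rec}
There are $\delta\in(0,1)$, $L_0$ and $L$ such that $\mathrm I_n$ implies $\mathrm I_{n+1}$ for all $n\ge0$.
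\end{theorem}

\begin{proof}(of Theorems~\ref{t:main} and~\ref{t:type})
The empty relation gives $\mathrm I_0$. So with probability at least $1-\delta$ there are $n$-matchings for all $n$. By (M2) each vertex has finitely many possible partners. A subsequential limit of the matchings therefore satisfies (M3) and gives every vertex a partner. Choosing one partner for each vertex of $K$ defines an $(L,1,L)$-rough isometry.

The existence of such a map does not depend on either root. Applying the Lyons--Schramm theorem in each variable shows that it has probability one. Theorem~\ref{t:main} follows, as there are countably many clusters. For Theorem~\ref{t:type}, fix $p_0\in(p_c,p_{2\to2})$. By Fubini's theorem there is a graph $Y_G$ roughly isometric to almost every infinite cluster at $p_0$. Now apply Theorem~\ref{t:main} to $p$ and $p_0$.
\end{proof}

The main step uses an asymmetric version of a matching.

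\begin{definition}
We say that $X'$ \emph{hosts} $X$, with parameter $\rho$, if there is a relation which satisfies (M1) and (M3) in both directions, gives partners also to the vertices of $X$ of depth $n$, and satisfies
\begin{equation}\label{e:host}
\dep(x')\le\rho+L_0\dep(x),\qquad \dep(x)\le\rho+L_0(\dep(x')+1)\qquad\text{whenever }x\sim x'.
\end{equation}
\end{definition}

\begin{proposition}[Embedding estimate]\label{p:embed}
There are $c_0,\delta_0>0$ such that for each $\delta'>0$ there is a $\rho$ with the following property. If $\delta\le\delta_0$, $L_0\ge\rho$, $L\ge\rho L_0$ and $\mathrm I_n$ holds, then
\[
\mu_\infty\big(K:\ \mu'_\infty(K'\text{ hosts }K)\ge c_0\big)\ge1-\delta'.
\]
\end{proposition}

Assuming $\mathrm I_n$, call an infinite rooted graph \emph{good} if it is $n$-matched with a $\mu'_\infty$-random cluster with probability at least $1-\sqrt\delta$. By Markov's inequality,
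\begin{equation}\label{e:good}
\mu_\infty(K\text{ is not good})\le\sqrt\delta.
\end{equation}

\section{Construction of Blocks}\label{s:blocks}

Here and in the next section $K\sim\mu$. Edges that are bridges of $K$ are oriented away from the root, and $K_e$ is the part of $K$ behind a bridge $e$, rooted at the head of $e$.

\subsection{Loops}
Let $\sigma=\varepsilon w$. A \emph{type} is a sequence $\alpha=(v_1,\dots,v_k;a)$ of vertices with $k\ge0$. We call the $v_i$ its \emph{marks} and $a$ its \emph{end}. Define
\[
I_\alpha=\1_{v_1}*\sigma*\1_{v_1^{-1}v_2}*\sigma*\cdots*\sigma*\1_{v_k^{-1}a}*w,\qquad
\wt(\alpha,\alpha')=\sum_xI_\alpha(x)I_{\alpha'}(x),
\]
where $I_\alpha=\1_a*w$ if $k=0$. The weight will bound the chance that objects near $a$ and $a'$ collide when an insertion is made at each mark. For types without marks it equals $W(a,a')$.

Put $\Lambda_1=\Lambda(\Delta+r+1)/\eta$. Independently of each other and of the percolation, \emph{flag} each unordered pair of types, having $k$ and $k'$ marks, with probability
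\[
1-\exp\big(-\Lambda_1(k+k'+2)\wt(\alpha,\alpha')\big).
\]
From now on a cluster carries the flags of those pairs whose vertices all lie in it.

Let $X$ be a finite set of vertices. An \emph{arm} from $x\in X$ is a self-avoiding path from $x$, possibly of length zero, with no other vertex in $X$. Some of its vertices other than $x$ may be marked. Its type lists the marks in order, followed by its last vertex. A \emph{loop} from $(x,y)\in X^2$ is a pair of edge-disjoint arms from $x$ and $y$, and its length is the sum of their lengths. A loop is \emph{active} if its edges are open and at least one of the following holds.
\begin{enumerate}
\item[(a)] Its length is at least $R$, and its two ends are equal or adjacent in $G$.
\item[(b)] Its pair of types is flagged, and it has a mark or has length at least $r/2$.
\end{enumerate}
Apply BK to the segments between the marks, and sum over the types. This gives
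\begin{equation}\label{e:Q}
\sum_\ell e^{\kappa\ell}\,\P(\text{there is an active loop of length $\ell$ from }(x,y))\le Q(x,y),
\end{equation}
where, with $U$ the indicator of the unit ball of $G$,
\begin{align*}
Q={}&e^{-\kappa R}\,\hat\tau*U*\hat\tau+2\Lambda_1e^{-\kappa r/2}\,\hat\tau*W*\hat\tau\\
&+\Lambda_1\sum_{k+k'\ge1}(k+k'+2)\,\hat\tau*(\sigma*\hat\tau)^{*k}*W*(\hat\tau*\sigma)^{*k'}*\hat\tau .
\end{align*}
Fix $R$ so that the first term has norm at most $\kappa/(8\Delta+4)$. Whatever $\Lambda$ and $\eta$ are, we can then take $r$ large and even, and $\varepsilon$ small, so that
\begin{equation}\label{e:Qsmall}
(2\Delta+1)\|Q\|\le\kappa/2.
\end{equation}

\subsection{Blocks}
Start with $X=\{o\}$ and examine the pairs $(x,y)\in X^2$ in a queue, adding new pairs as $X$ grows. If there is an active loop from $(x,y)$, add to $X$ the vertices of the first one in a fixed enumeration, and examine the same pair again. Otherwise retire the pair. No active loop can later appear from a retired pair. Hence the limiting set $\bar X$ has no active loops.

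\begin{lemma}\label{l:closure}
$\E e^{\kappa|\bar X|/2}\le e^\kappa$.
\end{lemma}
\begin{proof}
Any history of the process is the intersection of a decreasing event with the event that certain edges are open and certain pairs are flagged. These edges and pairs have all their vertices in the current set $X$. The existence of a new active loop of a given length is an increasing event, and it depends only on edges and pairs having a vertex outside $X$. By Harris' inequality, \eqref{e:Q} therefore holds conditionally on the history.

Let $\ell_i$ be the length added at step $i$, which is zero if the pair $(x_i,y_i)$ is retired. It follows that $\exp\sum_{i\le j}(\kappa\ell_i-Q(x_i,y_i))$ is a supermartingale. Each added loop uses up an edge at $x_i$ or $y_i$, so each pair is examined at most $2\Delta+1$ times. By~\eqref{e:Qsmall}, $\sum_iQ(x_i,y_i)\le\kappa|X|/2$. Also $|X|\le1+\sum_i\ell_i$. So the supermartingale is at least $e^{\kappa|X|/2-\kappa}$, and Fatou's lemma finishes the proof.
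\end{proof}

The \emph{root block} $Z$ is the set of vertices of $K$ that cannot be separated from $\bar X$ by deleting one edge. It is connected. By Menger's theorem, each vertex of $Z\setminus\bar X$ is the common end of the two arms of an open loop, whose length must be less than $R$. Hence $|Z|\le\Delta^{R+1}|\bar X|$, and \emph{$|Z|$ has an exponential tail, uniformly in $\Lambda,\eta,r,\varepsilon$}.

The edges of $K$ leaving $Z$ are bridges, called its \emph{exits}. For each exit $e$ we repeat the construction inside $K_e$, translating the enumerations to the new root. This partitions $K$ into a tree of finite \emph{blocks}. The exit leading into a block is its \emph{entrance}. We write $K_Z$ for the union of a block $Z$ and everything behind its exits, and $\bar X_Z$ for its set $\bar X$. Deleting $K_e$ for some exits $e$ of the root block does not change the root block.

Let $a,a'\in K$, and let $Z$ be the last block with $a,a'\in K_Z$. We call it their \emph{meet}. No single edge separates both vertices from $\bar X_Z$. So Menger's theorem gives the following.
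\begin{quote}
$(\star)$ There is an open loop from $\bar X_Z$ with ends $a$ and $a'$. Each arm crosses, in order, all the bridges that separate its end from $Z$.
\end{quote}
In particular, suppose $e$ is an exit and $a\in K_e$ is adjacent in $G$ to a vertex of $K\setminus K_e$. Then $a$ is within distance $R$ of $e$. So only boundedly many edges of $G$ join $K_e$ to the rest of $K$. Closing exits and applying Lemma~\ref{l:product}(a) now gives, for fixed oriented edges $e_1,\dots,e_k$ and nonnegative functions $\phi,\psi$ of rooted clusters,
\begin{equation}\label{e:cut}
\E\Big[\1_{\mathcal A}\;\phi\Big(K\setminus\bigcup_iK_{e_i}\Big)\prod_i\psi(K_{e_i})\Big]\le C^k\,\E\phi(K)\,(\E\psi(K))^k .
\end{equation}
Here $\mathcal A$ is the event that the $e_i$ are exits and none lies behind another. The constant $C$ depends only on $G,p,R$.

\subsection{Light exits}
A \emph{$Z$-pair} is a pair of types with the following three properties. Their ends have meet $Z$. The marks of each type are heads of distinct bridges separating its end from $Z$, listed in order. Either there is a mark, or one of the ends is at distance at least $r/2$ from $Z$. By $(\star)$, \emph{no $Z$-pair is flagged}.

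A vertex is \emph{near} an exit $e$ if it is the tail of $e$, or lies in $K_e$ at depth at most $r$. The \emph{load} of $e$ is the total weight of the $Z$-pairs having a mark or an end near $e$, where $Z$ ranges over the blocks for which $K_Z$ contains the tail of $e$. We call $e$ \emph{light} if its load is at most $\eta$, and \emph{heavy} otherwise. Considering pairs without marks, we see that for a light exit $e$,
\begin{equation}\label{e:light}
\sum_{x\in K\setminus K_e}W(y,x)\le\eta\qquad\text{for every $y\in K_e$ whose depth in $K_e$ lies in $[r/2,r]$.}
\end{equation}

\section{Estimates for good blocks}\label{s:good}

An exit $e$ is \emph{live} if $K_e$ is infinite. A \emph{fork} is a block with at most $n_0$ vertices and at least two live exits. A fork is \emph{usable} if it has a light entrance and a light exit $e$ with $K_e$ good. A union of blocks is \emph{rooted} if it is connected and contains $o$.

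\begin{proposition}\label{p:forks}
There are $n_0,C_1,\Lambda$ such that the following holds if $\delta_0$ is small enough. For each $\delta'>0$ there is a $D$ such that, whenever~\eqref{e:good} holds with $\delta\le\delta_0$, conditionally on $|K|=\infty$ and with probability at least $1-\delta'$, every finite rooted union of blocks $S$ satisfies
\begin{equation}\label{e:forks}
|S|\le C_1\,\#\{\text{usable forks in }S\}+D.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to make the unconditional probability that $K$ is infinite and~\eqref{e:forks} fails arbitrarily small.

\emph{Step 1: there are many forks.} A \emph{hub} is a fork, or a block $Z$ with $|Z|>n_0$ and $K_Z$ infinite. The components left when the hubs are removed are \emph{strands}. A strand has at most one exit leading to a hub. By~\eqref{e:cut} and~\cite{HH}, almost surely only finitely many exits $e$ have $K\setminus K_e$ finite, and the same is true inside each branch $K_f$. Hence all strands are finite.

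Given $S$, let $S'$ be the union of the hubs in $S$ and the strands meeting $S$, omitting those strands which have at most $n_1$ vertices and do not lead to a hub in $S$. Here $n_1$ is a constant chosen below. The set $S'$ is rooted or empty, and
\begin{equation}\label{e:prune}
|S|\le(1+\Delta n_1)|S'|+n_1.
\end{equation}
Let $F$ be the number of forks in $S'$ with at most one exit leading into $S'$.

Let $\lambda>1$ and $\vartheta\in(0,1)$. For a set $J$ of exits of the root block $Z$, let $c(Z,J)=1$ if $|Z|>n_0$ or $|J|\ge2$, and $c(Z,J)=\vartheta$ otherwise. Define $\Phi_0=0$ and
\begin{align*}
\Psi_{k+1}(K)&=\lambda^{|Z|}\sum_Jc(Z,J)\prod_{e\in J}\Phi_k(K_e),\\
\Phi_{k+1}(K)&=\Psi_{k+1}(K)+\lambda^{|K|}\1_{n_1<|K|<\infty}
+\sum_{e}\lambda^{|K\setminus K_e|}\big(\1_{|K\setminus K_e|>n_1}+\Psi_{k+1}(K_e)\big).
\end{align*}
The last sum is over all exits with $K\setminus K_e$ finite. Decomposing a nonempty $S'$ into hubs and strands shows that
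\[
\lambda^{|S'|}\vartheta^F\le\sup_k\Phi_k(K).
\]

Both $|Z|$ and the size of a finite cluster have exponential tails. Fix $\lambda$ close to one accordingly. Suppose that $\E\Phi_k\le x$ with $x$ small. By~\eqref{e:cut}, each exit in $J$ contributes a factor at most $Cx$, and $Z$ has at most $\Delta|Z|$ exits. The sum over all $J$ is then at most $e^{Cx|Z|}$, and the sum over $|J|\ge2$ is at most $(Cx|Z|)^2e^{Cx|Z|}$. Applying~\eqref{e:cut} also to the last sum, we get
\[
\E\Psi_{k+1}\le\epsilon(n_0)+C(\vartheta+x^2),\qquad \E\Phi_{k+1}\le\epsilon(n_1)+C\,\E\Psi_{k+1}.
\]
Here $\epsilon(j)\to0$ as $j\to\infty$, and $C$ does not depend on $n_0,n_1,\vartheta,x$. Choose $x$ small, then $n_0,n_1$ large and $\vartheta$ small, so that $\E\Phi_{k+1}\le x$. The $\Phi_k$ increase with $k$, so $\E\sup_k\Phi_k\le x$. Put $C_2=\log(1/\vartheta)/\log\lambda$. By Markov's inequality, with probability tending to one as $D_1\to\infty$, all the sets $S'$ satisfy
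\begin{equation}\label{e:skeleton}
|S'|\le C_2(F+D_1).
\end{equation}

\emph{Step 2: many of them are usable.} There are at most $C^s$ ways to choose a connected set $S'\ni o$ of $s$ vertices, a set of edges inside it to be its internal exits, and a further set of $j$ edges meeting it. Fix such a choice. We bound the probabilities of two events, in each of which $S'$ is a union of blocks with the chosen internal exits.

The first is that the $j$ edges are live exits leaving $S'$ whose branches are not good. By~\eqref{e:cut} and~\eqref{e:good}, its probability is at most $(C\sqrt{\delta_0})^j$.

The second is that the $j$ edges are heavy exits. Condition on the graph $K$, without its flags. Our choice determines the blocks $Z$ in $S'$, their $Z$-pairs, and the loads of the $j$ edges. A vertex is near at most $\Delta+r+1$ exits. So if all $j$ loads exceed $\eta$, then
\[
\sum\Lambda_1(k+k'+2)\wt(\alpha,\alpha')\ge\Lambda j,
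\]
where the sum is over these $Z$-pairs. None of them may be flagged, so the second event has probability at most $e^{-\Lambda j}$.

Let $\zeta=1/(4C_2)$. Take $\Lambda$ large and $\delta_0$ small, and sum over the choices with $j=\lceil\zeta s+D_2\rceil$. With probability tending to one as $D_2\to\infty$, every $S'$ has at most $\zeta|S'|+D_2$ exits of each of the two kinds.

Each of the $F$ forks has a live exit leaving $S'$. If the fork is not usable and is not the root block, then this exit or the entrance of the fork is of one of the two kinds. By~\eqref{e:skeleton}, the number of usable forks is at least
\[
F-1-2\zeta|S'|-2D_2\ge F/2-D_1/2-2D_2-1.
\]
These forks lie in $S$. Now~\eqref{e:prune} and~\eqref{e:skeleton} give~\eqref{e:forks}.
\end{proof}

\section{Constructions}\label{s:links}

We now describe the insertions, which use the law $\mu'$. Let $t$ be admissible for $\mu'$ and put $N=N_t$. Sample a cluster $A$ and a vertex $z\in A$ from the probability measure
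\[
N^{-1}\1_{d_A(o,z)=t}\;\mu'(dA).
\]
By translation invariance, $(z^{-1}A,z^{-1})$ has the same law as $(A,z)$. Let $\gamma,\gamma'$ be independent $t_0$-step simple random walks on $G$ from $o$, with endpoints $g,g'$.

A \emph{cut} of a rooted cluster $H$ is a pair $(\pi,x)$ as follows, where $r'$ is a constant chosen below. The path $\pi\subset H$ is self-avoiding and has length at most $t_0$. Its interior vertices have degree two, and its first vertex $u$ has depth in $[t-r',t+r']$. Removing the edges and the interior of $\pi$ leaves two components $H^-\ni o,u$ and $H^+\ni x$, at $G$-distance at least two from each other. Finally, $x$ is within $G$-distance $t_0$ of $u$.

For a probability density $\psi$ with respect to $\mu'$, let
\[
Y_\psi(H)=\sum_{\text{cuts of }H}\psi(x^{-1}H^+).
\]
For a fixed $(\pi,x)$, close the edges of $\pi$ and apply Lemma~\ref{l:product}(a). Summing over $(\pi,x)$ gives
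\begin{equation}\label{e:Y}
\int Y_\psi\,d\mu'\le C\,\E|B_{t+r'}|\le CN.
\end{equation}

Given $\psi$ and a good rooted graph $B$, consider the following conditions.
\begin{enumerate}
\item[(E1)] The spheres of radius $t$ around $o$ and $z$ in $A$ each have at most $\Lambda_0N$ vertices.
\item[(E2)] $A$ is infinite and $|z|>2t_0$. Every vertex of $A$ within $G$-distance $t_0$ of $o$ (respectively $z$) is within distance $r'$ of $o$ (respectively $z$).
\item[(E3)] For each $a\in A$ with $|a|\le t_0$, the graph $A$ rooted at $a$ is $n$-matched with $B$.
\item[(E4)] $Y_\psi(A)\le\Lambda_2N$.
\end{enumerate}

\begin{lemma}
There is $\Lambda_0$ such that for every $t_0$ there are $r',\Lambda_2$ for which (E1)--(E4) hold together with probability at least $1/2$. This holds for all large admissible $t$ and small $\delta_0$, uniformly in $\psi$ and $B$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:growth} and symmetry, (E1) fails with probability at most $C/\Lambda_0$. On (E1), the laws of $A$ and of $z^{-1}A$ are at most $\Lambda_0\mu'$. The law of $z$ is at most $\tau/N$. So, on (E1), condition (E2) fails with small probability if $r'$ and $t$ are large. Condition (E3) fails for an infinite $A$ with probability at most $\Lambda_0\Delta^{t_0+1}\sqrt{\delta_0}$. For (E4), use~\eqref{e:Y} and Markov's inequality.
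\end{proof}

A \emph{link} is the tuple $(A,z,\gamma,\gamma')$ conditioned on (E1)--(E4). The walks remain independent of $(A,z)$, and
\begin{equation}\label{e:link}
\text{the laws of $A$ and $z^{-1}A$ are at most $2\Lambda_0\mu'$, and those of $z$ and $z^{-1}$ are at most $2\tau/N$.}
\end{equation}
The next lemma expresses the gain from an insertion.

\begin{lemma}\label{l:join}
Let $H_1$ have law $\psi\mu'$, where $\psi\le\beta$, and be independent of the link. When $A$ and $zg'H_1$ are at $G$-distance at least two, join them by the connector of the walk $z\gamma'$. On this event the resulting graph $H$ has law at most $C_3(1+\beta/N)\mu'$, where $C_3$ does not depend on $t,\beta,\psi$ or $B$.
\end{lemma}
\begin{proof}
By (E2), the connector $\pi$ and the vertex $x=zg'$ form a cut of $H$ with $H^-=A$. Call a cut \emph{valid} if $Y_\psi(H^-)\le\Lambda_2N$. A given cut allows only boundedly many values of $z$. We fix $(\pi,x)$, apply the modification from Lemma~\ref{l:product}(b), and sum. The density of $H$ is then at most
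\[
\frac CN\sum_{\text{valid cuts of }H}\psi(x^{-1}H^+).
\]
Choose a valid cut whose first vertex $u$ is as deep as possible, and let $H^-$ be its root side. Consider any valid cut $(\tilde\pi,\tilde x)$, with first vertex $\tilde u$ and far side $\tilde H^+$.

If $u\in\tilde\pi\cup\tilde H^+$, then $\tilde u$ lies on every path from $o$ to $u$. This leaves at most $2r'+1$ choices of $\tilde u$, so these cuts contribute at most $C\beta$. Otherwise $\tilde\pi\cup\tilde H^+$ is connected and avoids $u$. It contains $\tilde u$, which lies in $H^-$ by the choice of $u$. So $(\tilde\pi,\tilde x)$ is a cut of $H^-$ with the same far side. These cuts contribute at most $Y_\psi(H^-)\le\Lambda_2N$.
\end{proof}

\section{Embedding estimate}\label{s:embed}

We prove Proposition~\ref{p:embed}. Fix an infinite $K$, and flags, for which~\eqref{e:forks} holds for all $S$. It suffices to construct a random infinite host of $K$ whose law is at most $c_0^{-1}\mu'$.

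\subsection{Cells}
A \emph{terminal} is a light exit $e$ with $K_e$ good which does not lie behind another such exit. The \emph{core} is $K$ with the branches behind the terminals removed. Every usable fork in the core has a terminal among its exits.

If the core contains a usable fork, choose one, $Z_0$, with no usable fork above it, and let $e_0$ be one of its terminals. Otherwise the core has at most $D$ vertices, and we let $e_0$ be any terminal. In both cases the tail of $e_0$ has depth at most $C_1+D$.

Let $S$ be a finite rooted union of blocks of the core which contains this tail and all core vertices of depth at most $n$. From now on we consider only terminals with tail in $S$. The entrances of the usable forks in $S$, other than $Z_0$, are called \emph{gates}. Removing the gates cuts $S$ into a tree of \emph{cells}. By~\eqref{e:forks},
\begin{equation}\label{e:cells}
\text{a rooted union of $j$ cells has at most $C_1j+D$ vertices.}
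\end{equation}
The \emph{entry terminal} of the root cell is $e_0$. For any other cell it is a chosen terminal of the fork just behind its gate.

Each terminal or gate $e$ is light and live. Take a geodesic $y_0,\dots,y_r$ in $K_e$ starting at its root. Since $\sum_{i,j}W(y_i,y_j)\le(r+1)\|W\|$, some $j\in[r/2,r]$ has $\sum_iW(y_j,y_i)\le2\|W\|$. We call $y_e=y_j$ the \emph{port} of $e$, and the path $e,y_0,\dots,y_j$ its \emph{route}.

For a cell $\cc$, let $\hat\cc$ be its union with the routes of all terminals and gates whose tails lie in $\cc$. These routes lie in disjoint branches of $K$. By~\eqref{e:light}, each port $y$ of $\hat\cc$ satisfies
\begin{equation}\label{e:port}
\sum_{x\in\hat\cc}W(y,x)\le2\|W\|+\eta,\qquad \sum_{\text{other ports }y'\text{ of }\hat\cc}W(y,y')\le\eta.
\end{equation}
We require $\eta<\Delta^{-t_0}$. Then all vertices of $\hat\cc$ within $G$-distance $t_0$ of a port lie on its own route.

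To each terminal $e$ we assign an independent link, with $B=K_e$, and write $A_e$ for its cluster. A link has two ends. Attaching its \emph{upper end} at a port $y$ means placing its cluster as $ygA_e$, together with the walk $y\gamma$. Attaching its \emph{lower end} at a port $y'$ means adding the walk $\gamma'$, started from the placed vertex $z$, and translating the cell of $y'$ so that $y'$ is the endpoint of this walk. The attachments are as follows.
\begin{itemize}
\item If $e$ is not an entry terminal, only the upper end is attached, at $y_e$. We take $\psi=1$.
\item If $e$ is the entry terminal of the cell behind the gate $f$, the upper end is attached at the port $y_f$ of the parent cell and the lower end at $y_e$.
\item If $e=e_0$, only the lower end is attached, at $y_e$. This link uses a larger admissible $t'$, with $N'=N_{t'}\ge N$.
\end{itemize}
The densities $\psi$ for the entry terminals are chosen in \S\ref{s:law}. The estimates in \S\ref{s:collide} hold for every choice.

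\subsection{Collisions}\label{s:collide}
The \emph{bodies} are the placed graphs $\hat\cc$ and the placed links, each link consisting of its cluster and the walks in use. They form a tree. A \emph{collision} is the event that two given bodies come within $G$-distance one. For a link and a cell attached to it, we ignore the walk that attaches them. A collision depends only on the links along the path between the two bodies, including the bodies themselves.

\begin{lemma}\label{l:collide}
If $t_0$ is large, $\eta$ is small given $t_0$, and $N$ is large given $r$ and $\varepsilon$, then the collisions satisfy~\eqref{e:LLL}.
\end{lemma}
\begin{proof}
The \emph{intensity} of a random set is the function giving the probability that a vertex is within $G$-distance one of the set. View a link from a port $y$ at either of its ends. By~\eqref{e:w} and~\eqref{e:link}, the intensities of its cluster, its far walk and its near walk are at most
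\[
C_0b^{-t_0}w(y,\cdot),\qquad C_0N^{-1}w(y,\cdot),\qquad C_0w(y,\cdot)
\]
respectively, where $C_0$ does not depend on $t_0$.

By~\eqref{e:port}, a link collides with a cell attached to it with probability at most $C_0(b^{-t_0}+N^{-1})(2\|W\|+\eta)$. Two links attached at ports $y,y'$ of the same cell collide with probability at most $9C_0^2W(y,y')$, and the sum of this over $y'$ is at most $9C_0^2\eta$. These collisions have $v(E)\le2$. We choose $t_0$ and $\eta$ so that, for large $N$, they contribute at most $1/8$ to~\eqref{e:LLL}.

For any other collision $E$, the path between the two bodies passes through $k\ge1$ intermediate links, corresponding to $k$ gates. Consider the first and last cells on this path. We \emph{anchor} the two bodies at vertices of these cells as follows. A vertex of a cell is anchored at itself. A route, and a link attached to that route, are anchored at the tail of its terminal or gate. In the coordinates of the cell, each item anchored at $a$ has intensity at most $C_*w(a,\cdot)$. Here $C_*$ may depend on $r,n_0,t_0$ but not on $N$.

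Let $f$ be a gate with head $v$, and let $e$ be the entry terminal of the cell behind it. Relative to its parent, this cell is translated by
\[
y_f\,gzg'\,y_e^{-1}=v\xi v^{-1},\qquad\text{where }\xi=(v^{-1}y_f)\,gzg'\,(y_e^{-1}v).
\]
Both bracketed factors have length at most $r+n_0+1$. By~\eqref{e:w} and~\eqref{e:link}, after enlarging $C_*$, the law of $\xi$ is at most $C_*w/N=(C_*/\varepsilon N)\sigma$.

Let $a,a'$ be anchors of the two bodies, and let $Z$ be their meet. Let $\alpha$ be the type with end $a$ whose marks are the heads of the gates between $Z$ and $a$, and define $\alpha'$ likewise. This is a $Z$-pair with $k$ marks in total. Work in the coordinates of the cell containing $Z$. The links are independent, so the intensities of the two items are bounded by multiples of $I_\alpha$ and $I_{\alpha'}$, and
\[
\P(E)\le C\,C_*^2\Big(\frac{C_*}{\varepsilon N}\Big)^k\sum_{a,a'}\wt(\alpha,\alpha').
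\]

Now fix a link and sum over the collisions of this kind that depend on it. If the link is intermediate, the $Z$-pair has a mark at the head of its gate. If the link is one of the two bodies, the $Z$-pair has an end at the tail of its terminal or of its gate. In either case the pair is counted in the load of one of these light exits. Each pair of anchors arises from at most $(\Delta+1)^2$ pairs of bodies, and $v(E)\le k+2$. The contribution to~\eqref{e:LLL} is therefore at most
\[
C\eta\,C_*^2\,\sup_{k\ge1}\Big(\frac{2C_*}{\varepsilon N}\Big)^k,
\]
which is at most $1/8$ for large $N$.
\end{proof}

\subsection{The law of the host}\label{s:law}
When there are no collisions, we replace each walk by its connector between the cell and the cluster that it attaches. The interior vertices of the connectors have degree two, and the result is a connected subgraph of $G$.

For a cell $\cc$, consider only $\hat\cc$ and the bodies beyond it, excluding the link of its entry terminal. Condition on the absence of collisions among these bodies. Let $H(\cc)$ be the resulting graph, translated so that the port of the entry terminal is $o$. Working from the leaves of the tree to its root, we show that $H(\cc)$ has a density with respect to $\mu'$ bounded by a number $\beta(\cc)$. This density is the $\psi$ used in (E4) for the entry terminal of $\cc$.

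We claim that one can take
\begin{equation}\label{e:beta}
\beta(\cc)=C_4^{|\cc|}\prod_{\cc'\text{ child of }\cc}\max\big(1,\beta(\cc')/N\big),
\end{equation}
with $C_4$ independent of $N$ and $\delta$.

First condition only on the absence of collisions within the subtree of each child. The graphs $H(\cc')$ and the links at the non-entry ports of $\hat\cc$ are then independent. Each remaining collision depends on one of these links, of which there are at most $\Delta|\cc|$. By the local lemma and Lemma~\ref{l:collide}, all the remaining collisions are avoided with conditional probability at least $(3/4)^{\Delta|\cc|}$.

On this event, the graph attached at a non-entry port is either a cluster $A_e$, or a cluster $A_e$ joined to some $H(\cc')$. Its law is at most $2\Lambda_0\mu'$ in the first case, by~\eqref{e:link}, and at most $C_3(1+\beta(\cc')/N)\mu'$ in the second, by Lemma~\ref{l:join}. At each port there are boundedly many choices for the upper connector and for the position of the root of $A_e$. Fix these choices and apply Lemma~\ref{l:product}(b), with $F$ the union of $\hat\cc$ and the upper connectors. Since $|F|\le C|\cc|$, summing over the choices proves~\eqref{e:beta}.

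Now fix $t$ so that, in addition to the earlier requirements, $N\ge C_4^{C_1}$. Expanding~\eqref{e:beta} and using~\eqref{e:cells}, we obtain for the root cell $\cc_0$
\[
\beta(\cc_0)\le\max C_4^{\,s}N^{-(j-1)}\le NC_4^D.
\]
The maximum is over rooted unions of $j$ cells having $s$ vertices in total.

Choose $t'$ with $N'\ge NC_4^D$. Let $H$ be the whole construction, conditioned on no collisions and rooted at the root of $A_{e_0}$. Given no collisions beyond the link of $e_0$, the remaining ones are avoided with probability at least $3/4$. By Lemma~\ref{l:join}, the law of $H$ is therefore at most $\frac43\cdot2C_3\mu'$. Put $c_0=3/(8C_3)$. \emph{This constant does not depend on $D$, $\delta$ or $\delta'$.} As $H$ is infinite, it remains to check that it hosts $K$.

\subsection{The correspondence}
Let $a_e$ be the endpoint in $A_e$ of its upper connector, and let $a_{e_0}$ be the root of $H$. Every path from the root of $H$ into $A_e$ passes through $a_e$. By (E3), there is an $n$-matching of $K_e$ with $A_e$ rooted at $a_e$. Call the part of $H$ outside the $A_e$ the \emph{frame}.

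We define a relation between $K$ and $H$ by taking all these $n$-matchings, together with the following pairs. Each vertex of $S$ is related to its copy. The other vertices of each route, and the interior vertices of the connector attached to it, are related to the tail of the corresponding terminal or gate.

By (E2) there is $\rho_1$, depending only on $t',r',t_0,r,n_0,C_1,D$, which bounds all of the following distances:
\begin{itemize}
\item between frame partners of equal or adjacent vertices of $S$;
\item between the partners of two frame vertices that are equal, adjacent, or on the two connectors of one link;
\item from $a_e$ to the connector endpoints in $A_e$, and to the frame partners of the tail of $e$;
\item from the head of $e$ to the partners of the interior vertices of the connectors of $A_e$;
\item from the root of $H$ to the copy of $o$, and from $o$ to the head of $e_0$.
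\end{itemize}
Put $\rho=4\rho_1$, and assume $L_0\ge\rho$ and $L\ge\rho L_0$.

\emph{Partners.} A vertex of $K$ of depth at most $n$ lies in $S$, or has depth less than $n$ in some $K_e$. A vertex of $H$ of depth less than $n$ lies in the frame, or is at distance less than $n$ from $a_e$ in some $A_e$. All these vertices have partners.

\emph{Depths.} Following a geodesic, we see that the frame partners of a vertex of $S$ of depth $j$ have depth at most $\rho_1(j+2)$. The same bound holds for $a_e$ if this vertex is the tail of $e$. A vertex of depth $i$ in $K_e$ has depth $j+1+i$ in $K$. By (M2), its partners have depth at most
\[
\rho_1(j+2)+L_0(i+1)\le\rho+L_0(j+1+i).
\]
In the other direction, the partner of a frame vertex of depth $j$ has depth at most $\rho_1(j+2)$. So does the head of $e$ if $a_e$ has depth $j$. A vertex of $A_e$ at distance $i$ from $a_e$ then has depth $j+i$, and its partners have depth at most $\rho+L_0(j+i+1)$. This proves~\eqref{e:host}.

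\emph{Neighbours.} Inside a single $K_e$ or $A_e$, property (M3) is inherited. Inside $S$ or the frame it holds with the bound $\rho_1$. Any other edge is a terminal, or joins a connector to some $A_e$. Its endpoint in $K_e$ or $A_e$ is within distance $\rho_1$ of the root of that graph. By (M2), the partners of the two endpoints are at distance at most $L_0(\rho_1+1)+\rho_1\le L$.

Thus $H$ hosts $K$, and Proposition~\ref{p:embed} is proved. \hfill$\Box$

\section{Proof of the Recursive Theorem}\label{s:finish}

\subsection{Splitting a cluster}

\begin{lemma}\label{l:split}
For all $m\ge1$ and $\epsilon>0$ there are $\rho'$ and a coupling of $K\sim\mu_\infty$ with independent $P_0,\dots,P_m\sim\mu_\infty$ such that the following hold with probability at least $1-\epsilon$.
\begin{enumerate}
\item[(i)] $K$ consists of $P_0$ and translates of $P_1,\dots,P_m$, all disjoint, joined in a tree by connectors.
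\item[(ii)] The roots of these parts and all vertices of the connectors have depth at most $\rho'$ in $K$.
\item[(iii)] For $i\ge1$, each vertex of $P_i$ has strictly smaller depth in $P_i$ than in $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to treat $m=1$, since we can split $P_0$ repeatedly. Property (ii) then follows by taking $\rho'$ large.

Let $A,B\sim\mu_\infty$ be independent. Let $F(A)$ be the smallest ball around the root of $A$ with at least $M$ vertices, so that $M\le|F(A)|\le(\Delta+1)M$. Choose $z$ uniformly in $F(A)$. Run an $s$-step random walk on $G$ from $z$, and let $x$ be its endpoint. If $A$ and $xB$ are at $G$-distance at least two, join them by the connector of the walk. Let $\nu_M$ be the sub-probability law of the resulting graph $H$.

Before we condition on being infinite, a vertex $y$ belongs to $A$, given $F(A)$, with probability at most $\sum_{u\in F(A)}\tau(u,y)$. By~\eqref{e:w}, the joining therefore fails with probability at most
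\[
Cb^{-s}\,\E\sum_{y\in A}w(z,y)\le Cb^{-s}\|w*\tau\|.
\]
Fix $s$ so that this is at most $\epsilon$.

Let $u$ be the first vertex of the connector, and let $v$ be whichever of $u,z$ has smaller depth. The ball of radius $\dep(v)-1$ is the same in $H$ as in $A$, and it has fewer than $M$ vertices. So $v\in F(H)$. Given $H$, there are thus at most $CM$ possibilities for $z$ and the walk, and each has weight at most $1/M$. By Lemma~\ref{l:product}(b), the densities $f_M=d\nu_M/d\mu_\infty$ are bounded uniformly in $M$.

As $M\to\infty$, the vertex $z$ leaves every finite set in probability, and $\tau$ tends to zero at infinity. So $H$ agrees with $A$ in any fixed ball of $G$, apart from an event of vanishing probability. Consequently a weak limit point $f$ of $(f_M)$ in $L^2(\mu_\infty)$ satisfies $f\le1$ and $\int f\,d\mu_\infty\ge1-\epsilon$. By Mazur's lemma, a finite convex combination of the $f_M$, with all $M$ as large as we wish, is within $2\epsilon$ of $1$ in $L^1$. Choose $M$ at random with these weights. We can then couple $K\sim\mu_\infty$ with $(P_0,P_1)=(A,B)$ so that $K=H$ with probability $1-O(\epsilon)$.

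Finally, the depth in $B$ of the last vertex of the connector is tight, while its depth in $H$ tends to infinity with $M$. So (iii) holds with probability tending to one.
\end{proof}

\subsection{Proof of Theorem~\ref{t:rec}}
Take $c_0,\delta_0$ for which Proposition~\ref{p:embed} holds both as stated and with $p,p'$ exchanged. We may assume $c_0\le1$. Fix $\delta\le\delta_0$ with $\sqrt\delta\le c_0/20$.

Assume $\mathrm I_n$. Let $P_0,\dots,P_m\sim\mu_\infty$ and $P'_0,\dots,P'_m\sim\mu'_\infty$ be independent. On each side, goodness and hosting refer to the law of the other side. Call a part \emph{poor} if it has index $0$ or is not good. By~\eqref{e:good} and Hoeffding's inequality, we can choose $m$, depending only on $\delta$ and $c_0$, so that the following hold with probability at least $1-\delta/4$.
\begin{enumerate}
\item[(a)] Each side has at most $2\sqrt\delta\,m$ poor parts.
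\item[(b)] Each good part is $n$-matched with all but at most $2\sqrt\delta\,m$ parts on the other side.
\item[(c)] Each part whose set of hosts has measure at least $c_0$ is hosted by at least $c_0m/2$ parts on the other side.
\end{enumerate}
Put $\delta'=\delta/(8m+8)$ and take $\rho$ from Proposition~\ref{p:embed}, for both orders of $p,p'$. Take $\rho'$ from Lemma~\ref{l:split} with $\epsilon=\delta/4$, for both laws. Set
\[
L_0=\rho+\rho',\qquad L=L_0(\rho+2\rho'+4).
\]
None of these choices depends on $n$. With probability at least $1-\delta$, properties (a)--(c) hold, the hosts of every part have measure at least $c_0$, and independent clusters $K\sim\mu_\infty$, $K'\sim\mu'_\infty$ split into these parts as in Lemma~\ref{l:split}. We show that $K$ and $K'$ are then $(n+1)$-matched.

Since $c_0/2\ge4\sqrt\delta$, we can greedily assign to the poor parts distinct hosts on the other side that are not poor. Equal numbers of parts remain on the two sides, at least $(1-4\sqrt\delta)m\ge4\sqrt\delta\,m$ on each. By (b), each remaining part is $n$-matched with at least half of the remaining parts on the other side. Hall's theorem pairs them off. Take the union of the relations for all the pairs. In addition, relate the interior vertices of the connectors in each cluster to the root of the other cluster.

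A vertex of depth at most $n$ in $K$ lies in a connector, or in $P_0$, or at depth less than $n$ in another part. Since $P_0$ is hosted, the vertex has a partner in each case. This gives (M1) at level $n+1$.

Let $x\in K$ have depth $j$. If $x\in P_0$, then by~\eqref{e:host} its partners have depth at most $\rho+L_0j$ in their part. If $x$ lies in another part, its depth there is at most $j-1$, and the same bound holds by (M2) or~\eqref{e:host}. So the partners have depth at most $\rho'+\rho+L_0j=L_0(j+1)$ in $K'$. The pairs involving connectors satisfy this bound as well, because $\rho'\le L_0$. This gives (M2).

Finally, take two related pairs whose vertices in $K$ are equal or adjacent. If both come from the relation of a single part, (M3) is inherited. Otherwise both vertices in $K$ have depth at most $\rho'+1$. By (M2), their partners are at distance at most $2L_0(\rho'+2)\le L$.

The same arguments apply with $K$ and $K'$ exchanged. This proves $\mathrm I_{n+1}$, and with it Theorems~\ref{t:rec}, \ref{t:main} and~\ref{t:type}. \hfill$\Box$

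\begin{thebibliography}{99}
\bibitem{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36 (1984), 107--143.
\bibitem{AS} N. Alon and J. H. Spencer. \emph{The Probabilistic Method}, 4th edition. Wiley, 2016.
\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly. Lipschitz embeddings of random fields. \emph{Probab. Theory Related Fields} 172 (2018). arXiv:1609.01273.
\bibitem{BS} R. Basu and A. Sly. Lipschitz embeddings of random sequences. \emph{Probab. Theory Related Fields} 159 (2014). arXiv:1204.2931.
\bibitem{Grimmett} G. Grimmett. \emph{Percolation}, 2nd edition. Springer, 1999.
\bibitem{HH} J. Hermon and T. Hutchcroft. Supercritical percolation on nonamenable graphs: isoperimetry, analyticity, and exponential decay of the cluster size distribution. \emph{Invent. Math.} 224 (2021). arXiv:1904.10448.
\bibitem{HutHyp} T. Hutchcroft. Percolation on hyperbolic graphs. \emph{Geom. Funct. Anal.} 29 (2019). arXiv:1804.10191.
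\bibitem{HutNon} T. Hutchcroft. Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs. \emph{J. Amer. Math. Soc.} 33 (2020).
\bibitem{HutL2} T. Hutchcroft. The $L^2$ boundedness condition in nonamenable percolation. \emph{Electron. J. Probab.} 25 (2020). arXiv:1904.05804.
\bibitem{LYZ} Z. Li, R. Yu and T. Zheng. Quasi-isometric rigidity for random subsets in products of trees. arXiv:2606.05089, 2026.
\bibitem{LS} R. Lyons and O. Schramm. Indistinguishability of percolation clusters. \emph{Ann. Probab.} 27 (1999), 1809--1836.
\bibitem{OAI} OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, github.com/openai/math, September 2026.
\bibitem{PSN} I. Pak and T. Smirnova-Nagnibeda. On non-uniqueness of percolation on nonamenable Cayley graphs. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 330 (2000), 495--500.
\bibitem{Peled} R. Peled. On rough isometries of Poisson processes on the line. \emph{Ann. Appl. Probab.} 20 (2010), 462--494.
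\end{thebibliography}

\end{document}
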